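\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\E{\mathbb E}\def\P{\mathbb P}
\def\N{\mathcal N}\def\D{\mathcal D}\def\T{\mathcal T}\def\O{\mathcal O}\def\A{\mathcal A}\def\G{\mathcal G}
\def\e{\mathbf e}\def\eps{\varepsilon}\def\m{\mathfrak m}\def\g{\mathfrak g}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Jac}{Jac}\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}\newtheorem{rem}{Remark}

\title[Jacobians of random graphs in total variation]{The Cohen--Lenstra Heuristic for Jacobians of Random Graphs Holds in Total Variation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the asymptotic distribution, in total variation, of the entire Jacobian of an Erd\H{o}s--R\'enyi random graph with its duality pairing. It is the measure predicted by Clancy, Kaplan, Leake, Payne, and Wood, multiplied by an explicit log-normal function of the order of the group. This settles their main conjecture for bounded test functions: it holds for every bounded function that has a mean value, and it fails for some others because they detect the size of the group. We also obtain a local limit theorem, in total variation, for the number of spanning trees, and hence the distribution of its prime factors.
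\end{abstract}

\maketitle

\section{Introduction}

The Jacobian of a dense random graph is a very large finite abelian group, and experiments suggest that it has no arithmetic structure beyond a canonical pairing. Clancy, Leake, and Payne \cite{CLP} proposed that a group with pairing should occur with frequency inversely proportional to its order times its number of automorphisms. Clancy, Kaplan, Leake, Payne, and Wood \cite[Conjecture~1]{CKLPW} conjectured that this weighting gives the limiting average of every bounded function of the Jacobian.

Wood \cite{Wood} found the distribution of the Sylow subgroups at any fixed finite set of primes, and Hodges \cite{Hodges} included their pairings. Shen \cite{Shen} obtained rates of convergence for symmetric matrices with independent entries. Nguyen and Wood \cite{NW} proved that the Jacobian of $G(n,1/2)$ is cyclic with the conjectured probability. These theorems do not determine how the order of the group factors, or what the pairing is at its large prime factors. In this paper we find the distribution of the whole group with its pairing.

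\subsection{The pairing}
A duality pairing on a finite abelian group is a nondegenerate symmetric bilinear map $\delta$ to $\Q/\Z$. The cokernel of a nonsingular symmetric integer matrix $A$ has the pairing $x^tA^{-1}y$, and $\Jac(G)$ is the cokernel of the reduced Laplacian of a connected graph $G$. Its order is the number of spanning trees. From now on, a \emph{group} $\Gamma$ comes with a duality pairing, and isomorphisms preserve it. Put
\[
w(\Gamma)=\frac1{\#\Gamma\cdot\#\Aut\Gamma},\qquad \m(N)=\sum_{\#\Gamma=N}\frac1{\#\Aut\Gamma},\qquad \kappa=\prod_{i\ge1}\zeta(2i+1)^{-1}.
\]

\subsection{Results}
Fix $0<q<1$, and let $\varphi_n$ be the normal density with mean
\[
a_n=(n-2)\log n+(n-1)\log q-(1-q)/q
\]
and variance $2(1-q)/q$. Janson \cite{Janson} proved that $\log\#\Jac(G(n,q))-a_n$ converges weakly to the centered normal law with this variance.

\begin{thm}\label{main}
As $n\to\infty$,
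\[
\sum_{\Gamma}\left|\,\P\bigl(\Jac(G(n,q))\cong\Gamma\bigr)-\frac{\kappa\,\varphi_n(\log\#\Gamma)}{\#\Gamma\cdot\#\Aut\Gamma}\right|\longrightarrow0,
\]
where the sum is over all isomorphism classes of groups with pairing.
\end{thm}

Say that $F$ has \emph{mean value} $\overline F$ if $\kappa X^{-1}\sum_{\#\Gamma\le X}F(\Gamma)/\#\Aut\Gamma\to\overline F$.

\begin{cor}\label{conj}
If $F$ is bounded and has a mean value, then Conjecture~1 of \cite{CKLPW} holds for $F$. That is,
\[
\lim_{n\to\infty}\E F(\Jac(G(n,q)))=\lim_{X\to\infty}\frac{\sum_{\#\Gamma\le X}w(\Gamma)F(\Gamma)}{\sum_{\#\Gamma\le X}w(\Gamma)}=\overline F .
\]
\end{cor}

\begin{rem}
Some hypothesis is necessary. Let $F$ indicate that $|\log\#\Gamma-a_j|\le\sqrt{\log j}$ for some $j$. Then the first limit is $1$ and the second is $0$, since $a_{j+1}-a_j\sim\log j$. Theorem~\ref{main} supplies the correct asymptotic for every bounded $F$.
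\end{rem}

\begin{cor}\label{trees}
Let $N$ be the number of spanning trees of $G(n,q)$.
\begin{enumerate}
\item The law of $N$ is within $o(1)$, in total variation, of $\kappa\varphi_n(\log N)\m(N)/N$. Given the underlying abelian group, the pairing is asymptotically uniform among all duality pairings on it.
\item For $u\ge1$, the probability that $N$ has no prime factor above $N^{1/u}$ tends to the Dickman function $\rho(u)$.
\item The number of prime factors of $N$, with multiplicity, is asymptotically normal with mean and variance $\log n$, and is even with probability tending to $1/2$.
\end{enumerate}
\end{cor}

\subsection{The method}
One vertex carries about $n$ random bits, while the Jacobian has about $n\log n$. So exposing one vertex cannot by itself produce equidistribution. We instead merge several pairs of vertices and split them again one at a time. Each splitting uses up one element of the Jacobian and creates another, and the element used is a random sum of elements like the one created. Hence entropy increases until both are nearly uniform (Section~\ref{S:entropy}).

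The pairings of these elements are small real numbers, so they are never exactly uniform. The main point is to show that, apart from these real numbers, $M$ elements lose only $o(M^2)$ in entropy. The $cM^2$ random edges among the split vertices then make up for this loss, leaving only congruence conditions and the size of the group (Section~\ref{S:approx}). These are treated in Sections~\ref{S:local} and~\ref{S:order}.

Several ideas come from elsewhere. Reshuffling the neighbors of two vertices is used in \cite{NW}. Our entropy argument is in the spirit of the sumset calculus \cite{Tao} and of sums of dilates \cite{Bukh}, and we reduce correlations by conditioning as in \cite{RT}. We also use Odlyzko's subspace argument \cite{Odlyzko}, Hahn--Banach decompositions \cite{Gowers}, and the quadratic large sieve \cite{HB}.

\subsection{Conventions}
Constants $c,C$ depend only on $q$. A quantity is \emph{moderate} if it is at most $\exp((\log n)^{O(1)})$, and \emph{negligible} if it is smaller than the reciprocal of every moderate quantity. An event is \emph{overwhelming} if it fails with negligible probability, and \emph{likely} if it fails with probability $n^{-\omega(1)}$.

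We write $H,h,I$ for entropy, differential entropy, and mutual information. Our discrete variables take $\exp(n^{O(1)})$ values and our continuous ones contain Gaussian noise of inverse moderate width. So unlikely events change entropies by $o(1)$, and we ignore them. Each $\N$ is an independent standard Gaussian vector. We write $\e(x)=e^{2\pi ix}$, $\|x\|$ for the distance from $x\in\R$ to $\Z$, and $\gamma=1/100$. For a group, $D$ is the order, $\lambda$ the exponent, and $\lambda_2$ the second largest invariant factor.

We use the following form of Bernstein's inequality. Consider a random vector of moderate size and polylogarithmic dimension, with integer or real coordinates, the latter containing noise as above. If its characteristic function is negligible outside a box with sides $A_i$, then translation by $(h_i)$ changes its law by $O(\sum A_i|h_i|)$, up to a negligible error, in total variation. To see this, multiply the characteristic function by a smooth cutoff and apply the usual $L^1$ inequality.

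\section{Marked Groups}

In this section we collect facts about the measure $w$.

\subsection{Local invariants}
For $8\mid R$, let $\Gamma_R$ be the sum of the Sylow subgroups at primes dividing $R$, and put
\[
\iota_R(\Gamma)=\bigl(\Gamma_R,\ D/\#\Gamma_R \bmod R,\ \g(\Gamma)\bigr),\qquad
\g(\Gamma)=(\#\Gamma_{\rm odd})^{-1/2}\sum_{x\in\Gamma_{\rm odd}}\e(2\delta(x,x)).
\]
The first two coordinates determine $\g$ up to sign. For a positive definite integer matrix $A$ of size $j$, the oddity formula \cite[Ch.~15]{CS} gives $\g(\coker A)=\e((j-\operatorname{oddity}A)/8)$. The oddity is an additive $2$-adic invariant, equal to $u$ for the unit form $\langle u\rangle$.

A function of $\iota_R$ is \emph{local of modulus $R$} if its value on $\coker A$, for positive definite $A$ of any given size, depends only on $A$ modulo $R$. Products of local functions are local. Functions of $D$ modulo $r$ are local. By Hensel's lemma, so is any function of $\iota_r$ supported where $\Gamma_r$ is a fixed group $\Gamma^0$, with modulus $(r\,\#\Gamma^0)^3$.

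Let $\mu_p=w\prod_{i\ge1}(1-p^{1-2i})$ be the probability measure on $p$-groups from \cite{CKLPW}. Let $\nu_R$ be the law of $\iota_R$ in which the Sylow subgroups have laws $\mu_p$, the residue is a uniform unit, and the sign of $\g$ is fair, all independently.

\begin{lemma}\label{mass}
Consider groups with $n\le\log D\le n^2$, and let $Q$ be moderate.
\begin{enumerate}
\item Their total weight is $O(n^2)$. Those for which a square exceeding $y^2$ divides $D$ have weight $O(n^2y^{-1/2})$. Those for which the $Q$-smooth part of $D$ exceeds $y$ have weight $O(n^3y^{-1/\log Q})$.
\item If $R\le Q$, $\psi$ is a bounded function of $\iota_R$, and $\omega$ is $Q$-Lipschitz and supported in $[n,n^2]$, then $\kappa\sum w(\Gamma)\psi(\Gamma)\omega(\log D)-\nu_R(\psi)\int\omega$ is negligible.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\m$ is multiplicative and $\m(p)=1$. An abelian $p$-group of rank $r$ has at least $4^{-r}\#(\Gamma\otimes\Gamma)$ group automorphisms, so it contributes at most $4^r/\#{\wedge^2\Gamma}$ to $\m$. Summing over all invariant factors but the largest gives $\m(p^a)\le C$. Part (1) now follows by Rankin's trick. Also
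\begin{equation}\label{conv}
\m=1*\m_0,\qquad \sum_j|\m_0(j)|j^{-2/3}<\infty,\qquad \sum_j\m_0(j)/j=1/\kappa,
\end{equation}
since $\m_0$ is supported on squarefull numbers and each $\mu_p$ has total mass one.

For (2), we may fix $\Gamma_R$, of order at most $e^{\sqrt n}$. By \eqref{conv}, the order of the complement is equidistributed among units modulo $R$, with a power saving. Outside a negligible set, some prime divides this order exactly once, and changing the pairing at that prime reverses the sign of $\g$.
\end{proof}

\subsection{Pivoting}
A \emph{marked group} is a tuple $\sigma=(\Gamma;x_1,\dots,x_M;S)$, where $x_i\in\Gamma$ and $S$ is a symmetric rational matrix with $S_{ij}\equiv-\delta(x_i,x_j)$ modulo $\Z$. An integer matrix $\left(\begin{smallmatrix}A&X\\X^t&C\end{smallmatrix}\right)$ gives a marked group, with $\Gamma=\coker A$ and $S=C-X^tA^{-1}X$. Every marked group arises this way, since every group is such a cokernel \cite{Wall}.

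We can change the marks by $\GL_M(\Z)$, or add an integer symmetric matrix to $S$. If $S_{ii}\ne0$ we can also \emph{pivot} at $i$. This adjoins the $i$th row and column to $A$, and replaces $x_i$ by the class $e_i$ of the new basis vector. Intrinsically, the new group is
\[
\Gamma'=\{(x,s)\in\Gamma\times\Q: s\equiv-\delta(x,x_i)\}/\langle(x_i,S_{ii})\rangle,
\]
with pairing $\delta(x,x')+ss'/S_{ii}$, and the new marks are $e_i=(0,1)$ and $(x_j,S_{ij})$. We have $\#\Gamma'=|S_{ii}|\#\Gamma$ and $\Gamma'/\langle e_i\rangle\cong\Gamma/\langle x_i\rangle$ as abelian groups. The new matrix has entries
\[
S'_{ii}=-1/S_{ii},\qquad S'_{ij}=-S_{ij}/S_{ii},\qquad S'_{jl}=S_{jl}-S_{ij}S_{il}/S_{ii}.
\]
Pivoting twice only changes the sign of $x_i$. So all three moves are bijective on isomorphism classes and preserve automorphism groups. Pivoting at every mark of a positive definite $S$ gives the matrix $-S^{-1}$ and a group that we denote by $[\sigma]$.

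Put $w(\sigma)=D^{-M-1}/\#\Aut\sigma$. Summing against $w(\sigma)$ is the same as applying $\sum_\Gamma w(\Gamma)\E_x\sum_S$, with independent uniform marks. A pivot multiplies both $w(\sigma)$ and Lebesgue measure $dS$ by $|S_{ii}|^{-M-1}$.

Let $M$ be polylogarithmic. Call $\Omega(S)$ \emph{regular} if its support has diameter $n^{O(1)}$ and its derivatives of order $j\le M^3$ are at most $n^{O(M^2+j)}$. For real frequencies $T=(T_{ij})_{i\le j}$, Poisson summation gives
\begin{equation}\label{poisson}
\E_x\sum_S\Omega(S)\e\Bigl(\sum T_{ij}S_{ij}\Bigr)=\sum_{k\text{ integral}}\widehat\Omega(k-T)\,\E_x\e\Bigl(-\sum k_{ij}\delta(x_i,x_j)\Bigr).
\end{equation}
Here $\sum_k|\widehat\Omega(k-T)|(1+|k-T|)\le n^{O(M^2)}$. By Cauchy--Schwarz, the last expectation is at most $\#(2k_{ij}\Gamma)^{-1/2}$ for each $i,j$. In particular, if $T=0$ and $\lambda\ge e^{\sqrt n}$, then \eqref{poisson} is $\int\Omega$ up to a negligible error. By Lemma~\ref{mass}, groups with smaller exponent and $n\le\log D\le n^2$ have negligible weight.

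\section{Splitting Vertices of a Random Graph}

In this section we construct marked groups from $G=G(n,q)$ and prove the estimates on $G$ that are needed later.

\subsection{The model}
Let $W$ be a polylogarithmic integer, to be chosen last. Fix distinct vertices $u_i,v_i$ for $i\le W$. Let $U$ be the set of these vertices and $B$ its complement. Define $\eps_i\in\{0,\pm1\}^B$ as the indicator of the neighbors of $u_i$ minus that of the neighbors of $v_i$, and let $J_i$ be its support. Call $G$ \emph{balanced} if every $\eps_i$ has sum zero.

\begin{lemma}\label{balanced}
Conditioning $G$ to be balanced changes the law of $\Jac(G)$ by $o(1)$.
\end{lemma}

\begin{proof}
Let $Y$ count the ordered choices of $U$ that make $G$ balanced. Conditioning and then relabeling at random multiplies the law of $G$ by $Y/\E Y$. Each of the $W$ equations has probability $\varpi\asymp n^{-1/2}$. Given two choices of $U$, expose the edges inside their union. If they are disjoint, the $2W$ equations are independent, with probabilities $(1+O(W^2/n))\varpi$. A fraction at most $(CW^2/n)^s$ of pairs of choices share $s$ vertices, and then the same holds after dropping at most $s$ equations. Hence $\E Y^2\sim(\E Y)^2$.
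\end{proof}

Until further notice $G$ is balanced. This conditioning has inverse moderate probability, so overwhelming events stay overwhelming. In particular, the Laplacian $L$ overwhelmingly satisfies the standard bound
\begin{equation}\label{spectral}
\|L-q(nI-\mathbf 1\mathbf 1^t)\|_{\rm op}\le n^{1/2+o(1)}.
\end{equation}

Call $\{i,j\}$ \emph{switchable} if the edges between $\{u_i,v_i\}$ and $\{u_j,v_j\}$ form a perfect matching. Let the bit $b_{ij}$ record which matching it is. Let $Z$ record all of $G$ except these bits, the edges $u_iv_i$, and the signs of the $\eps_i$ on the sets $J_i$. Given $Z$, these data are independent, the bits are fair, and $\eps_i$ is a uniform sign vector on $J_i$ with sum zero. The model is symmetric under permutations of the $W$ pairs.

Let $G_t$ be obtained by merging $u_i$ with $v_i$ for each $i>t$. Let $\Gamma_t=\Jac(G_t)$ have order $D_t$. Thus $\Gamma_t=\Lambda_t^*/\Lambda_t$, where $\Lambda_t$ is the lattice of integer functions on $G_t$ modulo constants, with the form given by $L$. Write $\G_t$ for the inverse form.

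For $i>t$, let $x_i\in\Gamma_t$ be the class of $L\mathbf 1_{u_i}$. For $i\le t$, let $e_i$ be the class of $\mathbf 1_{u_i}-\mathbf 1_{v_i}$. Adjoining the functions $\mathbf 1_{u_i}$ to $\Lambda_k$ gives a marked group $(\Gamma_k;x_{k+1},\dots,x_t;S)$. Pivoting at all its marks gives $(\Gamma_t;e_{k+1},\dots,e_t;-S^{-1})$. The basic observation is that, for $j\le t<i$, \emph{flipping $b_{ij}$ fixes $G_t$ and changes $x_i$ by $\pm e_j$}.

Put $\bar s=qn/2$, $f_i=(\mathbf 1_{u_i}-\mathbf 1_{v_i})/2$, and $\beta_{ij}=f_i^tLf_j$. For $i\ne j$ we have $\beta_{ij}\in\{0,\pm\frac14,\pm\frac12\}$, and flipping $b_{ij}$ changes it by $1$. Overwhelmingly, $S_{ii}=\bar s+O(n^{1/2+o(1)})$ and
\begin{equation}\label{entry}
-2qn(S_{ij}-\beta_{ij})=\tfrac12\eps_i\cdot\eps_j+\eps_i^t\Xi\eps_j+z_{ij}+O(n^{-1/2+o(1)})\qquad(i\ne j).
\end{equation}
Here $\Xi$ is determined by $Z$ and has norm $n^{-1/2+o(1)}$. The number $z_{ij}=n^{o(1)}$ is determined by $Z$, $k$ and the bits, and its class modulo $1$ does not depend on the bits.

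Indeed, we may compute $S$ using $f_i$ in place of $\mathbf 1_{u_i}$. The projection of $Lf_i$ to $\Lambda_0\otimes\R$ is $-\eps_i/2$ plus a vector on $U$ of norm $n^{o(1)}$ that is determined by $Z$. By \eqref{spectral}, $qn\G_0$ is within $n^{-1/2+o(1)}$ of the identity. With Hoeffding's inequality for the cross terms, this gives \eqref{entry} for $k=0$. Pivoting at $p\le k$ adds $4\beta_{ip}\beta_{pj}$ to $z_{ij}$.

Let $H_j$ be the component of $f_j$ that is $L$-orthogonal to $\Lambda_k$. For $\tau\in\R^{t-k}$, let $\theta_\tau=\G_t(\sum\tau_je_j)=\sum(S^{-1}\tau)_jH_j$. These functions are harmonic on $B$. Normalized to have mean zero, they satisfy
\begin{equation}\label{harm}
\|2qnH_j-\eps_j\|_{\ell^2(B)}\le n^{o(1)},\qquad
\Bigl\|(qn)^2\theta_\tau-\sum\tau_j\eps_j\Bigr\|_{\ell^2(B)}\le n^{o(1)}|\tau|,
\end{equation}
again by \eqref{spectral}. We identify characters of $\Gamma_t$ with functions from $G_t$ to $\R/\Z$, modulo constants, that are killed by the Laplacian. For integral $\tau$, the function $\theta_\tau$ is the character $\delta(\sum\tau_je_j,\cdot)$.

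\subsection{Harmonic functions modulo one}
For $J\subset B$, put $|\theta|_J^2=\min_\beta\sum_{v\in J}\|\theta(v)-\beta\|^2$. Let $Y$ be a random subset of $J$ with independent membership probabilities $q$ or $1/2$. Expanding the condition $\#Y=y$ in a Fourier series gives
\begin{equation}\label{slice}
\Bigl|\E\Bigl[\e\Bigl(\sum_{v\in Y}\theta(v)\Bigr)\Bigm|\#Y=y\Bigr]\Bigr|\le \exp(-c|\theta|_J^2)/\P(\#Y=y).
\end{equation}

\begin{lemma}\label{typical}
\begin{enumerate}
\item Overwhelmingly, $\#(J_i\cap J_j)\ge cn$, and $|\sum_{j\ne i}\alpha_j\eps_j|_{J_i}^2\ge cn\max\|\alpha_j\|^2$ whenever the maximum $\max\|\alpha_j\|$ is at least $1/n$. The same holds for $|\sum_j\alpha_j\eps_j|_B^2$.
\item Given $P\ge\log^5n$ indices $i$, it is likely that every two vertices of $B$ lie together in at least $cP$ of the sets $J_i$.
\item Let $\mathcal F$ be a set of $e^{o(n)}$ functions $B\to\R/\Z$, determined by the edges meeting $U$. Overwhelmingly, every $\theta$ with $L\theta\equiv0$ on $B$ is within $n^{-4}$ of a constant, provided that either {\rm(a)} it is within $n^{-7}$ of a constant at all but $n/\log^2n$ vertices, or {\rm(b)} it is within $n^{-10}$ on $B$ of a member of $\mathcal F$.
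\item It is likely that every $\Gamma_t$ has rank at most $3\log^2n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from Chernoff's bound in $G(n,q)$ and a union bound over a net of vectors $\alpha$. Part (2) follows from Chernoff's bound, since the $J_i$ are independent.

For (3), suppose that a fixed function $\psi$ has diameter more than $\eta$. Then some vertex $v$ has $\|\psi(v)-\psi(v')\|>\eta/2$ for half of the $v'\in B$. The edge $vv'$ changes $L\psi(v')$ by this amount. So the probability that $\|L\psi\|\le\eta/4$ throughout $B$ is at most $e^{-cn}$. For (a), apply this with $\eta=n^{-5}$ to a net of size $e^{o(n)}$. For (b), extend the members of $\mathcal F$ to $U$ by a net. Apply the same argument with $\eta=n^{-8}$ to the diameter on $B$, using only edges within $B$, and then apply (a).

For (4), put $s=\log^2n$. Let $A_j$ be the principal submatrix of the Laplacian of $G_t$ on the image of $U$ and the first $j$ vertices of $B$, where $n/3\le j\le\#B-s$. Overwhelmingly, the columns of $U$ restricted to the first $n/3$ vertices of $B$ are independent modulo every prime. (It suffices to check primes up to $(2W)!$, and each fails with probability $e^{-cn}$.) So the kernel of $A_j$ modulo $p$ projects injectively to the coordinates in $B$.

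Given $A_j$ and the edges meeting $U$, these coordinates of the next column are independent Bernoulli variables, and it is likely that their parameters lie in $[c,1-c]$. If the kernel has dimension at least $s$, the column is orthogonal to it with probability at most $(1-c)^s$. Otherwise the corank drops. At most $n^2$ primes divide $\det A_j$, so it is likely that every corank above $s$ drops at every step. The initial corank is at most $n/3+2W$, and the last $s$ steps add at most $s$.
\end{proof}

A character of $\Gamma_t$ that is within $n^{-4}$ of a constant is trivial, since its real lift has an integral Laplacian smaller than $1$. So (3a) never applies to a nontrivial character.

\begin{lemma}\label{LO}
Fix the edges meeting $U$, vectors $\xi,\zeta\in\R^B$, and $J\subset B$ with $\#J\ge cn$. Outside an event of probability $\exp(-n^{0.9})$, \eqref{spectral} implies the following. Let $\theta$ be a real function with $L\theta\in\R\xi$ on $B$ and $\max|\theta|\le\exp(n^{\gamma/10})$. Suppose that $T=\max_B|\theta|\ge n^{2\gamma}$, and that $\theta$ has variance at least $n^{-\gamma/2}T^2$ on $B$. Then $|\theta-\zeta|_J^2\ge n^\gamma$.
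\end{lemma}

\begin{proof}
Let $A\le2n^{1/2-\gamma}$ be a positive integer and $\mathcal I=[A/4n,An^{\gamma/2-1}]$. We show that
\begin{equation}\label{descent}
|s\theta|_B^2\ge n^\gamma\ \text{ for all }s\in\mathcal I\quad\Longrightarrow\quad|\theta-\zeta|_J^2\ge n^\gamma .
\end{equation}
This suffices, when it is also applied with $J=B$ and $\zeta=0$. If $T\le n^{0.6}$, take $A=\lceil n^{1/2+\gamma}/T\rceil$. Then $sT\le1/4$, and the hypothesis of \eqref{descent} follows from the variance bound. If $T>n^{0.6}$, take $A=\lceil n^{0.45}\rceil$. Then $n^{2\gamma}\le sT\le T/2$, and the hypothesis follows by induction on $T$.

Assume the hypothesis. By random sampling, some $Y\subset B$ of size about $n^{1-\gamma/4}$ has $|s\theta|_Y^2\ge cn^{3\gamma/4}$ for all $s\in\mathcal I$. Up to errors $n^{-10}$, there are $e^{o(n)}$ choices for $A$, $Y$, the values of $\theta$ on $Y\cup U$, the multiple of $\xi$, and the constant $\beta$ attaining $|\theta-\zeta|_J$. Fix these, and define $\theta$ on $B\setminus Y$ by its equation. Condition on all edges except those from $B\setminus Y$ to $Y$, and on the degrees into $Y$. Then $\theta=L_0^{-1}\mathbf s+\text{const}$ on $B\setminus Y$. Here $L_0$ is the corresponding principal submatrix of $L$, and the variables $\mathbf s_v=\sum_{y\in Y,\,y\sim v}\theta(y)$ are independent.

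If $|\theta-\zeta|_J^2\le2n^\gamma$, then
\[
\prod_{v\in J\setminus Y}\frac{2+\cos2\pi A(\theta(v)-\zeta(v)-\beta)}3\ge\exp(-CA^2n^\gamma)=e^{-o(n)}.
\]
The expectation of this product is at most the average of $|\E\e(A\alpha\cdot\theta)|$, where $\alpha$ has independent coordinates in $\{0,\pm1\}$ on $J\setminus Y$. Except with probability $e^{-cn}$, $\alpha$ takes each of the values $0$ and $1$ at least $cn$ times. Put $\psi=L_0^{-1}\alpha$. By \eqref{spectral}, $\|\psi\|_2\le Cn^{\gamma/4-1/2}$, and $qn\psi$ is within $n^{\gamma/4+o(1)}$ in $\ell^2$ of $\alpha$ plus a constant of size $O(n^{\gamma/4})$. Hence $A|\psi(v)|\in\mathcal I$ for $cn$ vertices $v$.

Also by \eqref{spectral}, all but $o(n)$ vertices have a degree into $Y$ whose probability is at least $\exp(-n^{o(1)})$. Now \eqref{slice} gives $|\E\e(A\psi\cdot\mathbf s)|\le e^{-n}$. Markov's inequality and the union bound prove \eqref{descent}.
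\end{proof}

By \eqref{harm} and Lemma~\ref{typical}(1), Lemma~\ref{LO} applies with $\xi=0$ to real combinations of the $H_j$. In particular, overwhelmingly,
\begin{equation}\label{spread}
|\theta_\tau|^2_{J_i\cap J_j}\ge n^\gamma\quad\text{for all $i,j$ and all moderate $\tau$ with }|\tau|\ge n^{2+3\gamma}.
\end{equation}
Taking multiples, we see that distinct moderate integral $\tau$ give distinct characters.

\subsection{Two entropy estimates}
Fix $k\le t$ and put $m=t-k$. For $i>t$, let $\mathbf r=(S_{ij})_{k<j\le t}$ be the row of $x_i$ in the marked group based at $\Gamma_k$.

\begin{lemma}\label{row}
There is a number $\eta_m=O(m\log n)$, independent of $k$ and $i$, with the following property. Let $\mathcal Y$ be a function of $(Z,G_t)$ that determines $Z$. Add to $\mathbf r$ Gaussian noise whose covariance is determined by $\mathcal Y$, with eigenvalues inverse moderate and at most $n^{-4}$. Then $h(\mathbf r+\text{\rm noise}\mid\mathcal Y)=\eta_m+o(1)$.
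\end{lemma}

\begin{proof}
It suffices to show that the conditional law given $(Z,G_t)$ is overwhelmingly within $n^{-c}$, in total variation, of a law that depends only on $Z$ and the indices, and on $k$ only through a translation. The entropies then agree, since the densities are moderate.

Condition on everything except $\eps_i$. Write the left side of \eqref{entry}, with noise, as $I_j+z_{ij}+\xi_j$, where $I_j=\eps_i\cdot\eps_j/2$ lies in a coset of $\Z$ determined by $Z$. By \eqref{slice}, the characteristic function of $(I,\xi)$ at $(\alpha,\tau)$ is at most $n\exp(-c|\theta|_{J_i}^2)$, where
\[
\theta=\sum\alpha_j\eps_j+\sum\tau_j(2qnH_j-\eps_j).
\]
If $\tau$ is moderate and $|\tau|\ge n^{3\gamma}$, this is negligible by Lemma~\ref{LO}, with $\zeta$ ranging over a net of combinations of the $\eps_j$. If $|\tau|\le n^{3\gamma}$ and $\max\|\alpha_j\|\ge n^{4\gamma-1/2}$, it is negligible by \eqref{harm} and Lemma~\ref{typical}(1). By Bernstein's inequality, at a cost of $n^{-c}$ we may add $n^{-5\gamma}\N$ to $\xi$, and add $n^{1/2-5\gamma}\N$, rounded to integers, to $I$. This noise absorbs the original noise, the error in \eqref{entry}, and the integer part of $z_{ij}$.

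It remains to treat $(\eps_i\cdot\eps_j/\sqrt n,\ \eps_i^t\Xi\eps_j)_j$ with noise of width $n^{-5\gamma}$. Generate $\eps_i$ by choosing a uniform perfect matching of $J_i$ and orienting its edges independently. Given the matching, our vector is a sum of independent centered vectors, overwhelmingly of size $n^{-1/2+o(1)}$. Lindeberg replacement shows that it is within $n^{15\gamma-1/2+o(1)}$ of Gaussian. The covariances are quadratic forms in the $\eps_j$ with operator norm $n^{-1+o(1)}$. By the Hanson--Wright inequality, they are within $n^{-1/2+o(1)}$ of numbers determined by $Z$ and the matching. Finally, average over the matching and the bits $b_{ij}$, which are independent of $G_t$.
\end{proof}

Define $\pi:\Gamma_t\to(\R/\Z)^m$ by $\pi(x)=(\delta(x,e_j))_{k<j\le t}$. Let $c_1\ge\dots\ge c_A$ be the sequence containing $2^j$ exactly $\lceil\log^5n\rceil$ times, for each $0\le j\le\lceil10\log_2n\rceil$. Thus $A=O(\log^6n)$.

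\begin{lemma}\label{wide}
Let $y_1,\dots,y_A\in\Gamma_t$ be marks $x_i$ with distinct indices $i>t$, chosen using only the graph on $U$. Put $y=\sum c_ay_a$ and $\O=(\pi(y_a)+r_0\N)_a$, where $r_0\le1/n$ is inverse moderate. If $r_*$ is inverse moderate and $r_*\le r_0^{CmA}$, then
\[
H\bigl(y\mid Z,\,G_t,\,\text{\rm bits},\,\O,\,\pi(y)+r_*\N\bigr)\ge\E\log D_t+\tfrac m2\log(2\pi er_*^2)-o(1).
\]
\end{lemma}

\begin{proof}
Condition on $Z$, $G_t$ and the bits, so that the $y_a$ are independent. Write $J_a$ for their supports. By \eqref{slice}, the Fourier coefficient of $(y,\O)$ at a character $\theta$ and integral frequencies $(\tau_a)$ is at most
\[
\prod_a n\exp\bigl(-c|c_a\theta+\theta_{\tau_a}|_{J_a}^2-2\pi^2r_0^2|\tau_a|^2\bigr).
\]

First fix $(\tau_a)$. For a nontrivial character $\theta$, Lemma~\ref{typical}(3a) gives $cn^2/\log^2n$ pairs of vertices on which $\theta$ differs by at least $n^{-7}$. For each pair, some $2^j\theta$ differs by at least $1/4$. By Lemma~\ref{typical}(2), $\sum_a|c_a\theta|^2_{J_a}\ge cn\log^3n$. So at most one $\theta$ has $\sum_a|c_a\theta+\theta_{\tau_a}|^2_{J_a}\le n\log^2n$. Since $D_t\le n^n$, the others contribute negligibly in total. We may therefore also assume that $|\tau_a|\le r_0^{-2}$.

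Suppose that $|c_a\theta+\theta_{\tau_a}|^2_{J_a}\le n^\gamma/10$ for all $a$. Comparing consecutive indices and using \eqref{spread} gives $|\tau_a-(c_a/c_{a+1})\tau_{a+1}|\le n^{2+3\gamma}$. So with $\tau^*=\tau_1/c_1$ we have $|\tau_a-c_a\tau^*|\le An^{2+3\gamma}$. Put $\theta'=\theta+\theta_{\tau^*}$. By \eqref{harm}, $c_a\theta'$ is within $n^{4\gamma}$ in $\ell^2(J_a)$, modulo one, of a combination of $\mathbf 1$ and the $\eps_j$. Hence it is uniformly within $1/10$ on $J_a$ of one of $\exp(n^{9\gamma})$ functions determined by the edges meeting $U$. The sets $J_a$ with $c_a=2^j$ cover $B$, so these approximations determine $\theta'$ on $B$ to within $n^{-10}$.

By Lemma~\ref{typical}(3b), $\theta'$ has a real lift of size $n^{-4}$. The Laplacian of this lift is small and congruent to $\sum\tau_j^*e_j$. So the lift is $\theta_{\tau'}$, where $\tau'$ is small and $\tau^*-\tau'$ is integral. Thus $\theta=\theta_\tau$ for an integral $\tau$ with $|\tau|\le2r_0^{-2}$.

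Let $p$ be the joint density of $(y,\O)$. We have shown that, up to a negligible error, $D_tp$ is a trigonometric polynomial in $\pi(y)$ with these frequencies. Its coefficients are at most $r_0^{-O(mA)}$. Let $\tilde p$ be the density of $(\pi(y)+r_*\N,\O)$. Distinct moderate $\tau$ give distinct characters, so $\tilde p$ is the same polynomial up to $o(1)$. Therefore
\[
D_t\,p(y,\O)\le\tilde p(\pi(y)+r_*\N,\O)+o(1+|\N|).
\]
Since $\E(1/\tilde p)\le1$, it follows that $\E\log(\tilde p/p)\ge\log D_t-o(1)$. The entropy in question is $\E\log(\tilde p/p)$ plus the entropy of the noise.
\end{proof}

\section{Entropy of Marked Jacobians}\label{S:entropy}

In this section all entropies are conditional on $Z$, and the exponents in $\log^Cn$ do not depend on $W$ or on the parameter $\ell$ below.

Identify $\Gamma_t$ with a fixed representative of its class by a uniformly random isomorphism. Let $\D_m$ consist of this representative and $m$ of the marks $e_j$. By symmetry it does not matter which ones. Let $e$ be another such mark and let $x=x_{t+1}$. Define
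\begin{align*}
d^e_t(m)&=\E\log D_t-H(e\mid\D_m),&\Delta^e_t(m)&=d^e_t(m)+\eta_m-2m\log\bar s,\\
d^x_t(m)&=\E\log D_t-H(x\mid\D_m),&\Delta^x_t(m)&=d^x_t(m)+\eta_m-m\log\bar s.
\end{align*}
The $d$'s are nonnegative and increase with $m$. The $\Delta$'s discount the loss caused by the small size of the pairings. Let $\widehat H_t(m)$ be the entropy of the isomorphism class of $\Gamma_t$ with $m$ marks $e_j$, minus the expected logarithm of its number of automorphisms. Put
\[
\Phi_t(m)=(m+1)\E\log D_t+\sum_{j<m}(\eta_j-2j\log\bar s)-\widehat H_t(m).
\]
By the orbit--stabilizer formula, adding a mark increases $\widehat H$ by its conditional entropy. The pairings of the $e_j$ are small, so they determine $S^{-1}$. Pivoting is reversible, and $\E\log(D_{t+1}/D_t)=\log\bar s+O(n^{-1/3})$. Hence
\begin{equation}\label{conserve}
\begin{aligned}
\Phi_t(m+1)&=\Phi_t(m)+\Delta^e_t(m),\\
\Phi_{t+1}(m+1)&\le\Phi_t(m)+\Delta^x_t(m)+O(\log n).
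\end{aligned}
\end{equation}
Lemma~\ref{mass} and Gibbs' inequality give $\Phi_t(m)\ge-C(m^2+1)\log n$.

\begin{prop}\label{entropy}
There is a constant $C_0$ with the following property. If $\ell\ge\log^{C_0}n$, $W\ge\ell^{30}$, and $W/2\le t\le W$, then $\Phi_t(M)\le M^{7/4}$ for some $M\in[\ell^{2/3},\ell^2]$.
\end{prop}

We need two lemmas. The first says that uniform marks force the group itself to be spread out.

\begin{lemma}\label{reservoir}
We have $\Phi_t(0)\le(1+d)\log^Cn$, where $d=d^x_{t-1}(0)+d^e_t(0)$.
\end{lemma}

\begin{proof}
Write $\Gamma=\Gamma_{t-1}$ and $\Gamma'=\Gamma_t$, and write $D_t/D_{t-1}=a/b$ in lowest terms. Then $\delta(x_t,x_t)=-a/b$ and $\delta(e_t,e_t)=b/a$. The exponent of $\Gamma/\langle x_t\rangle\cong\Gamma'/\langle e_t\rangle$ is divisible by $\lambda_2$ and $\lambda_2'$, and divides $\gcd(\lambda,\lambda')$. So $\lambda_2,\lambda_2'\le(\lambda/b)(\lambda'/a)$.

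For a uniform element in place of $x_t$, the events $p^j\mid\lambda/b$ have probability at most $Cp^{-\lceil j/2\rceil}$, independently for different primes. Thus $(\lambda/b)^{1/\log n}$ would have expectation at most $\log^Cn$. By Gibbs' inequality, and the same argument for $e_t$, we get $\E\log(\lambda_2\lambda_2')\le(1+d)\log^Cn$. By Lemma~\ref{typical}(4), the same bound holds for $\E\log(D/\lambda)$ in both groups.

Let $\sigma_0$ be the divisor function. For uniform $x,x'\in\Gamma$,
\[
\P\bigl(\delta(x,x)=\delta(x',x')\bigr)\le\frac1\lambda\sum_{k\bmod\lambda}\frac1{\#(2k\Gamma)}\le\frac{2\sigma_0(\lambda)}\lambda .
\]
Gibbs' inequality then gives
\[
H(D_t)\ge H(\delta(x_t,x_t)\mid\Gamma)\ge\E\log\bigl(\lambda/2\sigma_0(\lambda)\bigr)-2d.
\]
The same holds with the two groups interchanged. Moreover, since $\sum_{N\le n^n}\sigma_0(N)^2/N=n^{O(1)}$,
\[
\E\log\sigma_0(D)\le\tfrac12(\E\log D-H(D))+O(\log n).
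\]
Adding the bounds for the two groups shows that $\E\log D_t-H(D_t)$ and $\E\log\sigma_0(D_t)$ are at most $(1+d)\log^Cn$.

Finally, a group of rank $r$ whose order has $j$ prime factors satisfies
\begin{equation}\label{aut}
\#\Aut\Gamma\le2^{j+1}\lambda_2^{r^2+1}.
\end{equation}
Indeed, each generator but the first maps into the $\lambda_2$-torsion. The coefficient of the first generator in its own image squares to $1$ modulo $\lambda/\lambda_2$. Since $\Phi_t(0)\le\E\log D_t-H(D_t)+\E\log\#\Aut\Gamma_t$, the lemma follows.
\end{proof}

Put $P_0=\lceil\log^9n\rceil$. Assume that $\ell^{20}\le t\le W-P_0$ and $m\le\ell\log^2n+1$, and drop the subscript $t$. The \emph{pool} consists of $x_{t+1},\dots,x_{t+P_0}$ and $P_0$ marks $e_j$ outside $\D_m$. Put
\[
d^*(m)=2P_0\E\log D_t-H(\text{pool}\mid\D_m),\qquad \iota(m)=d^*(m+1)-d^*(m).
\]
Thus $\iota(m)$ is the mutual information between a further mark $e_j$ and the pool, given $\D_m$. We claim that
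\begin{equation}\label{pool}
d^*(m)\le(1+d^e(m)+\iota(m))\log^Cn .
\end{equation}
Given the rest of the pool, each $e_j$ in it has entropy at least $\E\log D_t-d^e-\iota$. For $x_i$, take the first of $\log^2n$ further indices $j$ that is switchable with $i$. Flipping $b_{ij}$ preserves the law. So, given the rest of the pool, $x_i$ has the same entropy as $x_i\pm e_j$. This is at least $\E\log D_t-(d^e+\iota)\log^2n-1$, and \eqref{pool} follows.

The next lemma is the source of the entropy increase.

\begin{lemma}\label{gain}
With $\mathcal E=\iota(m)+d^*(m)/\ell+\log^7n$, we have
\[
\Delta^e(m)-\Delta^x(m)\ge\max(\Delta^e(m),0)/\log^7n-C\mathcal E .
\]
\end{lemma}

\begin{proof}
Condition on $\D_m$ throughout. For a random element $z$, put
\[
g(z,r)=H(z\mid\pi(z)+r\N)=H(z)-h(\pi(z)+r\N)+\tfrac m2\log(2\pi er^2)+o(1).
\]
Put $g_0(r)=\E\log D_t+\frac m2\log(2\pi er^2)$. For inverse moderate $r\le n^{-5}$,
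\begin{equation}\label{gxe}
g(x,r)=g_0(r)-\Delta^x+o(1),\qquad g(e,r)\ge g_0(r)-\Delta^e-O(\log n).
\end{equation}
The first statement is Lemma~\ref{row}, because $\pi(x)=S^{-1}\mathbf r$ and $S$ is known. For the second, regard $e$ as the mark created last, with pivot $s$ and row $\mathbf r$. Then $\pi(e)=-s^{-1}T\mathbf r$, where $T$ is the matrix of pairings of the marks in $\D_m$, and $\log\det(s^{-1}T)=-2m\log\bar s+o(1)$. Revealing $s$ to within $n^{-10}$ costs $O(\log n)$. Now apply Lemma~\ref{row} with $\mathcal Y=Z$ and $r=n^{-5}$. Decreasing $r$ only decreases $h$.

Put $r_a=n^{a-A-6}$ for $0\le a\le A$, and $r_*=r_0^{C(m+1)A}$. Name marks $e_{-1},\dots,e_A$ in the pool, and choose $A$ disjoint blocks of $\log^2n$ pool marks $x_i$. Let $x^{(a)}$ be the first mark in the $a$th block that is switchable with $e_a,e_{a-1},e_{a-2}$. For $r_*\le r\le n^{-5}$,
\begin{equation}\label{select}
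|g(x^{(a)},r)-g(x,r)|\le\mathcal E .
\end{equation}
To see this, choose the indices of the $e_a$ at random, as symmetry permits. Since $t\ge\ell^{20}$, it is likely that, given $Z$, the probability of selecting each $x_i$ is within $\ell^{-6}$ of its mean. For each value of $Z$, the conditional version of $\E\log D_t-g(x_i,r)$ is nonnegative and independent of this random choice. Its mean is the same for all $i$, and is at most $d^*+O(m\log(1/r_*))$. This proves \eqref{select}.

For $b\in\{0,1\}^3$, let $x^{(a)}_b$ be obtained by setting the three bits to $b$. Its joint law with the other variables is that of $x^{(a)}$ conditioned on an event of probability $1/8$. Hence $I(e_a;x^{(a)}_b)\le8(\iota+3)$. Conditioning on the version with the bit at $e_a$ flipped gives
\begin{equation}\label{lower}
g(x^{(a)}_b,r)\ge g(e,r)-C\mathcal E .
\end{equation}
The average of the left side over $b$ is at most $g(x^{(a)},r)$. Put $\mathcal K=\Delta^e-\Delta^x+C\mathcal E$, with $C$ large. Then \eqref{gxe}, \eqref{select} and \eqref{lower} give $\mathcal K\ge\mathcal E$ and
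\begin{equation}\label{absorb}
g(x^{(a)}_b,r)\le g(e,r)+8\mathcal K\quad\text{for every }b .
\end{equation}

Choose two settings of the bits, giving marks $y_a$ and
\[
F_a=y_a+e_a-e_{a-1}-\chi_ae_{a-2}\qquad(1\le a\le A),
\]
where terms with index below $1$ are omitted. Here $\chi_a\in\{0,1\}$ is chosen so that $c_a=c_{a+1}+\chi_{a+2}c_{a+2}$. Then
\[
\sum c_aF_a=y+e_A,\qquad y=\sum c_ay_a .
\]
Let $\O$ consist of all $\pi(y_a)+r_0\N$ and all $\pi(e_a)+r_a\N$. From $\O$ we can compute $\pi(F_a)$ with noise of width at most $(1+1/n)r_a$. So \eqref{absorb} gives $H(F_a\mid\O)\le g(e,r_a)+9\mathcal K$.

The mutual information between $e_a$ and the family consisting of the $y$'s and the other $e$'s is at most $8(\iota+O(A))$. Indeed, we may reveal all the reset bits that do not involve $e_a$, and condition on the values of the at most three that do. Given the $y$'s, the $F$'s determine the $e$'s. Therefore
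\[
I(y;y+e_A\mid\O)\le\sum_aH(F_a\mid\O)-H\bigl((e_a)\mid(y_a),\O\bigr)\le CA\mathcal K .
\]
This remains true if we also condition on $\pi(y+e_A)+r_*\N$. The entropy of $y+e_A$ is then at least $g_0(r_*)-o(1)$ by Lemma~\ref{wide}. Its entropy given $y$ as well is at most $g(e,r_*)$. So $g(e,r_*)\ge g_0(r_*)-CA\mathcal K$. By \eqref{lower}, \eqref{select} and \eqref{gxe}, we get $\Delta^x\le CA\mathcal K$, and hence $\Delta^e\le\mathcal K\log^7n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{entropy}]
Let a bar denote the average over $0\le m\le\ell\log^2n$ with weights $\ell^{-1}(1-1/\ell)^m$. Put $\Psi_t=\overline{\Phi_t(m+1)}$ and $\Delta_t=\max(\overline{\Delta^e_t},0)$. Summation by parts gives $\bar\iota\le2\overline{d^*}/\ell+o(1)$. So \eqref{pool} implies
\[
\overline{d^*_t}\le(\Delta_t+\ell)\log^Cn,\qquad\overline{\mathcal E}\le(1+\Delta_t/\ell)\log^Cn .
\]
By \eqref{conserve} and Lemma~\ref{gain},
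\[
\Psi_{t+1}\le\Psi_t-\Delta_t/\log^8n+\log^Cn .
\]
By \eqref{conserve} and Lemma~\ref{reservoir},
\[
\Psi_t=\Phi_t(0)+\ell\,\overline{\Delta^e_t}+o(1)\le\ell(1+\Delta_t+\Delta_{t-1})\log^Cn .
\]
Together these give $(1+1/(\ell\log^Cn))\Psi_{t+1}\le\Psi_{t-1}+\log^Cn$. Initially $\Psi\le n^{O(1)}$. So after $\ell^2$ steps, $\Psi_t$ and $\overline{d^*_t}$ are at most $\ell\log^Cn$.

Pivoting at all the $x_i$ in the pool gives, as in \eqref{conserve},
\[
\Phi_{t+P_0}(m+P_0)\le\Phi_t(m)+d^*_t(m)+O(P_0(m+P_0)\log n).
\]
Hence $\overline{\Phi_t(m+P_0+1)}\le\ell\log^Cn$ for every $t\in[W/2,W]$. The terms with $m<\ell^{2/3}$ contribute at least $-C\ell\log n$. So some $M\in[\ell^{2/3},\ell^2]$ has $\Phi_t(M)\le\ell\log^Cn\le M^{7/4}$.
\end{proof}

\begin{cor}\label{dominate}
For these $t$ and $M$, let $\sigma=(\Gamma_{t-M};x_{t-M+1},\dots,x_t;S)$, and let $b$ be the bits among its $M$ pairs. For each $Z$ there are regular functions $\Omega_b\ge0$, supported where $|S_{ii}-\bar s|\le n^{2/3}$ and $|S_{ij}|\le2$ for $i\neq j$, such that $\sum_b\int\Omega_b\le n^M$ and, with probability $1-o(1)$,
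\[
\P(\sigma,b\mid Z)\le\exp(M^{1.9})\,w(\sigma)\,\Omega_b(S).
\]
In particular, outside an event of probability $o(1)$, the law of $\Gamma_t$ is at most $e^{M^2}w$.
\end{cor}

\begin{proof}
Take the joint density of $b$ and the off-diagonal part of $S+n^{-3}\N$, given $Z$, and convolve it once more with the same Gaussian. Call the result $\Omega_b^0$. Let $\Omega_b$ be its product with a smooth cutoff to the stated box. By \eqref{entry}, $S+n^{-3}\N$ overwhelmingly determines $b$. By Jensen's inequality and Lemma~\ref{row}, applied row by row,
\[
-\E\log\Omega^0_b(S)\le\sum_{j<M}\eta_j+o(M).
\]
Therefore $Y=\log\bigl(\P(\sigma,b\mid Z)/w(\sigma)\Omega^0_b(S)\bigr)$ has expectation at most $\Phi_t(M)+O(M\log n)$.

By \eqref{poisson}, the measure $w\Omega_b$ has total mass at most $n^{M+3}$ on the relevant range of orders. So, ignoring an unlikely event, $\P(Y<-u)\le n^{M+3}e^{-u}$. Markov's inequality now gives the first claim. For the second, pivot at all the marks and apply \eqref{poisson}.
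\end{proof}

\section{Approximation by Local Functions}\label{S:approx}

Fix $\ell=\log^{C_0}n$, with $C_0$ large, and let $M$ be given by Proposition~\ref{entropy} at $t=W$. Put $z=e^{4M^2}$. Let $\T$ be the set of groups such that $|\log D-a_n|\le\log n$ and no square exceeding $z^2$ divides $D$. By Janson's theorem, Lemma~\ref{mass}, and Corollary~\ref{dominate}, $\Gamma_W\in\T$ with probability $1-o(1)$. Norms and inner products are those of $L^2(w)$. In this section, the bounds on moderate quantities do not depend on $W$.

\subsection{A single pivot}
For $F$ supported on $\T$ and $|\log D-a_n|\le3\log n$, put
\[
KF(\Gamma)=\E_{x\in\Gamma}\sum_{0<s\equiv-\delta(x,x)}s^{-1}F([\Gamma;x;s]).
\]

\begin{lemma}\label{jacobi}
For every moderate $Q$ there is a moderate $Q'$ with the following property. If $\|F\|\le1$, and $|\langle F,\psi\rangle|\le1/Q'$ for every local $\psi$ with $|\psi|\le1$ and modulus at most $Q'$, then $\|KF\|\le1/Q$.
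\end{lemma}

\begin{proof}
We use the bilinear estimate
\begin{equation}\label{bilinear}
\Bigl|\sum_{a\asymp X}\sum_{b\asymp Y}\alpha_a\beta_b\Bigl(\frac ba\Bigr)\Bigr|\le C\min(X,Y)^{-c}\sqrt{XY}\,\|\alpha\|_2\|\beta\|_2,
\end{equation}
with $a$ odd and squarefree. If $Y\ge X^3$ or $X\ge Y^3$, apply Cauchy--Schwarz in the longer variable and use periodicity. Otherwise, fix the square part and the $2$-part of $b$ and use Heath-Brown's inequality \cite{HB}. This states that $\sum_a|\sum_b\beta_b(\frac ba)|^2\ll_\epsilon(XY)^\epsilon(X+Y)\|\beta\|_2^2$ when both variables are odd and squarefree.

Let $\|F'\|\le1$. Then $\langle KF,F'\rangle$ is a sum of $F(\Gamma')\overline{F'(\Gamma)}$ over $\sigma=(\Gamma;x;s)$, or equivalently over the pivots $(\Gamma';e;-1/s)$, with weights $1/(DD'\#\Aut\sigma)$. Write $D'=hN$, where $h$ is the part of $D'$ at those primes $p$ with $p\mid2D$ or $p^2\mid D'$.

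If $p$ divides $D'$ exactly once, then $p\mid D$ precisely when the $p$-part of $e$ vanishes. For uniform $e$ these events are independent, with probabilities $1/p$. So for each $\Gamma'\in\T$, Rankin's trick shows that $h>Q_1$ for at most a fraction $(2z^3/Q_1)^{1/\log n}\log^Cn$ of the elements $e$. By Schur's test, we may discard these terms for a sufficiently large moderate $Q_1$.

Now fix the part of $(\Gamma',e)$ of order $h$, and fix $N$ modulo $8h^2$. There are moderately many choices. The remaining data are just $D$ and an odd squarefree $N$ coprime to $hD$, subject to conditions on $D$ alone. The rest of $\Gamma'$ is cyclic, generated by $e$, and its pairing is determined by $\delta(e,e)=D/D'$. Likewise, the part of $\Gamma$ prime to $h$ is cyclic, with pairing determined by $\delta(x,x)=-D'/D$. The other part of $\Gamma$ is determined by the fixed data and $D$. This is because multiplying the mark $e$ by a $p$-adic unit $u\equiv1\pmod h$ fixes it and multiplies its matrix by $u^2$. By \eqref{aut}, this part has moderately many automorphisms.

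Expanding in quadratic characters, we can thus write
\[
F(\Gamma')=\sum_{d'k'=N}\alpha(d',k')\Bigl(\frac D{d'}\Bigr),\qquad
\overline{F'(\Gamma)}=\sum_{dk=D}\beta(d,k)\Bigl(\frac Nd\Bigr),
\]
with $d$ odd and squarefree. By Parseval's identity, $\sum|\alpha|^2/d'k'$ and $\sum|\beta|^2/dk$ are moderate. By quadratic reciprocity, we must bound
\[
\sum_{(dk,\,d'k')=1}\frac{\alpha(d',k')\beta(d,k)}{dkd'k'}(-1)^{(d-1)(d'-1)/4}\Bigl(\frac k{d'}\Bigr)\Bigl(\frac{k'}d\Bigr).
\]
Split the variables into $n^{O(1)}$ dyadic ranges. If $d'$ and $k$ both exceed a sufficiently large moderate $Q_2$, apply \eqref{bilinear} to them, and then Cauchy--Schwarz to $d$ and $k'$. Proceed in the same way if $d$ and $k'$ both exceed $Q_2$. Since $D$ and $N$ exceed $e^n$, what remains has $d,d'\le2Q_2$ or $k,k'\le2Q_2$.

Fix the two small variables, and detect the coprimality of the other two by M\"obius inversion. Common divisors above $Q_3$ contribute at most a moderate multiple of $Q_3^{-1/\log n}$, by Schur's test and Rankin's trick. We are left with sums of $\alpha(d',k')/N$ over arithmetic progressions of moderate modulus, with one variable fixed. These are moderate combinations of inner products of $F$ with local functions. For fixed $d'$, the character involves only the pairing at primes dividing $d'$. For fixed $k'$, it involves $\g(\Gamma')$, the class of $N$ modulo $8$, and the pairing at primes dividing $hk'$. On $\T$, the condition that $N$ be squarefree involves only squares up to $z^2$. Taking $Q'$ large completes the proof.
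\end{proof}

\subsection{Resampling the bits}
A \emph{local polynomial} is a sum $\sum_jc_j\psi_j(\Gamma)D^{i\upsilon_j}$, where the $\psi_j$ are local and bounded by $1$, and where $\sum|c_j|$, the moduli, and the real numbers $\upsilon_j$ are moderate.

\begin{prop}\label{approx}
Let $\A$ be an event of probability $1-o(1)$ determined by $Z$ and $G_{W-M}$. There are a function $f:\T\to[0,\exp(2M^{1.9})]$ and a local polynomial $f_1$ such that
\[
f(\Gamma)w(\Gamma)\le\P(\Gamma_W\cong\Gamma,\ \A),\qquad\sum fw=1-o(1),\qquad\|(f-f_1)\mathbf 1_\T\|\le e^{-cM^2}.
\]
\end{prop}

\begin{proof}
Restrict to the event that $\A$ and the bound in Corollary~\ref{dominate} hold, and that $b$ has at least $cM^2$ bits. Then replace $b$ by an independent copy $b'$. This preserves the law of the graph and the event $\A$, and it replaces $\sigma$ by $\sigma+E_{b,b'}$ for an integer matrix $E_{b,b'}$. Let $fw$ be the resulting law of the Jacobian on $\T$. The bound on $f$ follows from \eqref{poisson}.

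Let $F$ be supported on $\T$, with $\|F\|\le1$. By Cauchy--Schwarz,
\[
|\langle f,F\rangle|^2\le e^{3M^{1.9}}\,\E_Z\sum_{\sigma,b}w(\sigma)\Omega_b(S)\,\E_{b',b''}F([\sigma+E_{b,b'}])\overline{F([\sigma+E_{b,b''}])}.
\]
The terms with $b'=b''$ contribute at most $e^{-cM^2}$, by \eqref{poisson}.

Otherwise the two marked groups are $\sigma_1$ and $\sigma_2=\sigma_1+E$, where $E\ne0$ has zero diagonal and entries $0,\pm1$. After a change of marks with bounded entries, $E=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)\oplus E'$. Pivot $\sigma_2$ at all marks but the first, obtaining a group $\Gamma$ with marks $x,e_2,\dots,e_M$. Replace $e_2$ by $x-e_2$, and put $y=(x-e_2,e_3,\dots,e_M)$. Then $[\sigma_2]=[\Gamma;x;s]$, where $s\in[1,n^2]$ is the diagonal entry of $x$. On the other hand, $[\sigma_1]$ is determined by $(\Gamma;y;S_y)$ alone. We recover it by pivoting at $x-e_2$, which accounts for the $2\times2$ block, and then undoing the pivots at $3,\dots,M$, subtracting $E'$, and pivoting again.

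All these moves are reversible, with pivots between $n^{-2}$ and $n^2$ in absolute value. So our term has the form
\[
\sum_\Gamma w(\Gamma)\,\E_{x,y}\sum_S\Omega'(S)F([\Gamma;x;s])F_1(\Gamma;y;S_y),
\]
where $\Omega'$ is regular and $F_1$ has moderate $L^2$ norm over the relevant $(\Gamma;y;S_y)$. Apply Poisson summation to the entries of $S$ between $x$ and $y$, and Mellin inversion in $s$. The dependence on $x$ is then through
\[
\E_x\sum_ss^{-1+i\upsilon}F([\Gamma;x;s])\,\e(-\delta(x,\tau\cdot y)),\qquad\tau\in\Z^{M-1},\ \upsilon\in\R .
\]
The coefficients are at most $e^{M^3}(1+|\tau|+|\upsilon|)^{-2M}$, so we may truncate to moderate $\tau$ and $\upsilon$.

If $\tau\ne0$, then $\tau\cdot y$ is uniform on a subgroup of order at least $\lambda/|\tau|$. Here $\lambda\ge e^n$, because $\Gamma$ is one pivot away from $\T$. By Parseval's identity these terms are negligible. The terms with $\tau=0$ are bounded by a moderate multiple of $\|K(FD^{i\upsilon})\|$.

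Lemma~\ref{jacobi} and the bound on $f$ now give a moderate $Q$ such that, for all $F$ on $\T$,
\[
|\langle f,F\rangle|\le e^{-cM^2}\|F\|+Q\sup|\langle F,\psi D^{i\upsilon}\rangle|.
\]
The supremum is over $|\upsilon|\le Q$ and local $\psi$ bounded by $1$, of modulus at most $Q$. The Hahn--Banach theorem gives $f_1$.
\end{proof}

\section{Averages of Local Functions}\label{S:local}

In this section we compare local functions of the Jacobian with those of a Haar random symmetric matrix.

\begin{prop}\label{local}
Let $Q$ be moderate and let $W$ be a sufficiently large power of $\log n$. There is an event $\A$ as in Proposition~\ref{approx} such that
\[
\bigl|\E\,\mathbf 1_\A\,(\psi(\Gamma_W)-\nu_R(\psi))\,D_W^{i\upsilon}\bigr|\le1/Q
\]
for all $|\upsilon|\le Q$ and all local $\psi$ of modulus $R\le Q$ with $|\psi|\le1$.
\end{prop}

\begin{proof}
Take a polylogarithmic $l\ge(\ell^4\log Q)^4$ and put $k=W-l$. For $R\le Q$, write $D_k=D_RD'$ with $D_R=\#(\Gamma_k)_R$, and let $\lambda'$ be the part of the exponent prime to $R$. By Corollary~\ref{dominate} and Lemma~\ref{mass}, with probability $1-o(1)$ we have $D_R\le e^{\sqrt l}$ and $\lambda'\ge e^n$ for all $R\le Q$. Include these conditions in $\A$, together with the conclusions of Lemma~\ref{typical} for $G_k$ and the last $l$ sets $J_i$.

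Apply Corollary~\ref{dominate} again at time $k$, with a larger value of $\ell$, to get $M_2\ge l^{20}$ marks. For $i,j>k$, let $P_1$ be the set of marks in the first half that are switchable with $i$. Let $P_2$ be the set in the second half that are switchable with $j$. We may assume that both have size at least $cM_2$.

Given $a\not\equiv0\pmod R$, choose $u\equiv a\pmod R$ divisible by $D'$. Let $\tau=u/R+t$, where $t\in n^{-1}\Z$ and $|t|\le2\exp(l^4)$. Put
\[
T=\E_{z,z'}\,\e\Bigl(\tau\sum_{p\in P_1,\,p'\in P_2}z_pz'_{p'}\G_k(e_p,e_{p'})\Bigr)\ge0,
\]
where the coordinates of $z$ and $z'$ are differences of two independent fair bits. We claim that, with probability $1-o(1)$,
\begin{equation}\label{bias}
T\le e^{-cM_2}\quad\text{for all these }i,j,R,a,t .
\end{equation}

We estimate the $s$th moment of $T$ under the measure in Corollary~\ref{dominate}, after pivoting at all its marks. Here $s$ is a small constant multiple of $M_2$. The frequency in \eqref{poisson} is $\tau N$, with $N=\sum_{h\le s}z_h\otimes z_h'$. Let $p_0$ be a prime dividing the denominator of $a/R$, and suppose that an entry $N_{pp'}$ is not divisible by $p_0$.

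If an integer $v$ is within $e^{\sqrt n}$ of $\tau N_{pp'}$, then $\#(2v\Gamma_k)>e^{\sqrt n}$. Otherwise $2d(Rv-uN_{pp'})$ would be a multiple of $\lambda'$ for some $d\le e^{\sqrt n}$, and hence zero, although $uN_{pp'}/R$ is not an integer. So such $N$ contribute negligibly to \eqref{poisson}.

Except with probability $e^{-csM_2}$, the $z_h$ have rank at least $s/2$ modulo $p_0$. In that case each column of $N$ independently vanishes modulo $p_0$ with probability at most $2^{-s/2}$. So the moment is at most $e^{-cM_2^2}$. This outweighs the factor $\exp(M_2^{1.9})$ and the number of choices, and Markov's inequality proves \eqref{bias}. Include \eqref{bias} in $\A$, and condition on $Z$ and $G_k$.

For each $p\mid R$, write the Gram matrix of $\Lambda_k\otimes\Z_p$ as $A_1\oplus A_2$. Here $A_1$ is unimodular, and $A_2\equiv0\pmod p$ has size at most $3\log^2n$. The Gram matrix of $\Lambda_W$ is then $\SL(\Z_p)$-equivalent to
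\[
A_1\oplus\begin{pmatrix}A_2&X\\X^t&S_1\end{pmatrix},\qquad S_1=S+X^tA_2^{-1}X,
\]
where $S$ is the matrix of the marks $x_{k+1},\dots,x_W$. The value $\psi(\Gamma_W)$ is a function of $X$ and $S_1$ modulo $R$. Also $D_W=D_k\det S$. After a smooth cutoff, $(\det S)^{i\upsilon}$ has a Fourier series with frequencies in $n^{-1}\Z$ and coefficients of total size at most $\exp(l^3)$. We may truncate the frequencies at $\exp(l^4)$.

With $u$ as above, $\e(a(S_1)_{ij}/R)$ is $\e(uS_{ij}/R)$ times a function of $X$ modulo $RD_R$. Expand $\psi$ in characters of $S_1$, and all functions of $X$ in characters of $X$. Consider a character whose coefficient $a_{ij}$ is nonzero modulo $R$ for some $i\ne j$, or with $2a_{ii}$ nonzero, in which case put $j=i$. Average over the bits $b_{ip}$ for $p\in P_1$ and $b_{jp'}$ for $p'\in P_2$. Two applications of Cauchy--Schwarz bound this average by $T^{1/4}$, for one of the frequencies in \eqref{bias}. These terms contribute at most $\exp(l^7-cM_2)$ in total. So we may add to $S_1$ an independent Haar random symmetric matrix, conditioned to have even diagonal if $p=2$, while leaving $D_W^{i\upsilon}$ unchanged.

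Except with probability $e^{-cl}$, the matrix $X$ is surjective modulo each $p\mid R$. Indeed, a nontrivial character of $\Gamma_k$ of order $p$ is nonconstant on $cl$ of the sets $J_i$, by Lemma~\ref{typical}. It vanishes on each corresponding $x_i$ with probability at most $3/4$, independently. There are at most $p^{3\log^2n}$ such characters. Similarly, except with probability $e^{-cl}$, the diagonal of $S_1$ modulo $2$ is not in the row space of $X$, because the edges $u_iv_i$ flip its entries independently.

Change basis so that $X=(I\ 0)$ and split off the resulting unimodular block. What remains is a Haar random symmetric matrix of size at least $l/2$. For $p=2$ it is conditioned to have a given nonzero diagonal modulo $2$. All nonzero diagonals are equivalent under $\SL$, so we may drop this condition at a cost of $e^{-cl}$.

By \cite[Theorem~2]{CKLPW}, a Haar random symmetric matrix of size $j$ over $\Z_p$ has cokernel a given $\Gamma$ of rank $r$ with probability
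\[
w(\Gamma)\prod_{i=j-r+1}^j(1-p^{-i})\prod_{i=1}^{\lceil(j-r)/2\rceil}(1-p^{1-2i}).
\]
This law is within $e^{-cj}$ of $\mu_p$.

Next, for units $u_1,u_2$, count the pairs of vectors modulo $p^3$ whose Gram matrix is $\langle u_1,u_2\rangle$. The events for two pairs are independent whenever the four vectors are independent modulo $p$. So this count has relative variance $O(p^{12-j})$. Biasing by it shows that the equivalence class of a Haar matrix is within $e^{-cj}$ of that of the sum of $\langle u_1,u_2\rangle$ and a Haar matrix of size $j-2$.

Comparing $\langle u_1,1\rangle$ with $\langle1,1\rangle$, and scaling a basis vector, shows that the unit part of the determinant is uniform given the cokernel. Comparing $\langle-1,-1\rangle$ with $\langle1,1\rangle$ at $p=2$ changes the oddity by $4$ and nothing else, so the sign of $\g$ is fair. Thus $\iota_R$ has law $\nu_R$ up to $e^{-cl}$, whatever the unimodular summand is. This proves the proposition.
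\end{proof}

\section{Distribution of the Order}\label{S:order}

In this section we strengthen Janson's theorem and then prove Theorem~\ref{main}.

\begin{prop}\label{order}
Let $X=\log\#\Jac(G(n,q))$. For every moderate $Q\ge n^3$, the law of $X+\N/Q$ is within $o(1)$ of $\varphi_n$ in total variation.
\end{prop}

\begin{proof}
Say that $X$ is \emph{smooth at scale $\rho$} if $X+\N/Q$ and $X+\rho\N$ are within $o(1)$ in total variation. We increase $\rho$ in stages.

First use the balanced model with $W=1$, and condition on $Z$ and the edge $u_1v_1$. Then $X=\log D_0+\log s$, where the pivot $s\approx\bar s$ is quadratic in $\eps_1$. Split $J_1$ into halves $J',J''$, and condition on the sum of $\eps_1$ over each. By Cauchy--Schwarz and \eqref{slice},
\[
|\E\e(ts)|^2\le n^{O(1)}\E_\xi\exp(-c|t\G_0\xi|_{J''}^2),
\]
up to a negligible error. Here $\xi$ is the difference of two independent sign patterns on $J'$. By \eqref{spectral}, $qn\G_0\xi$ is within $n^{o(1)}$ of $\xi$ in $\ell^2$. So Lemma~\ref{LO} shows that $\E\e(ts)$ is negligible for moderate $|t|\ge n^{1+3\gamma}$. After adding very small noise, $s$ therefore has, up to a negligible error, a density of total variation $O(n^{1+3\gamma})$. Hence $X$ is smooth at scale $n^{-2.04}$. By Lemma~\ref{balanced}, we may now return to $G(n,q)$.

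Bernstein's inequality gives the following principle. Suppose that $X$ is smooth at scale $\rho$ and that $X=X'+o(\rho)$ in probability. Suppose also that, with probability $1-o(1)$, a conditional characteristic function of $X'$ is negligible for $1/\rho'\le|t|\le n^{0.01}/\rho$. Then $X$ is smooth at scales $o(\rho')$.

Adding an edge $uv$ increases $X$ by $\ell_{uv}=\log(1+\G(\mathbf 1_u-\mathbf 1_v,\mathbf 1_u-\mathbf 1_v))$, where $\G$ is the inverse form. Expand $(L+q\mathbf 1\mathbf 1^t)^{-1}$ to three terms around the diagonal matrix of degrees. By \eqref{spectral},
\[
\ell_{uv}=1/\deg u+1/\deg v+c_n+O(n^{-5/2+o(1)}),
\]
where $c_n=O(n^{-2})$ is deterministic.

Condition on all edges outside a fixed matching of $n^{0.9}$ pairs. By the matrix determinant lemma, $X$ is a constant plus the sum of $\ell_{uv}$ over the pairs present. The error is bounded by the squared Hilbert--Schmidt norm of the off-diagonal terms, which is $n^{-2.1+o(1)}$.

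Let $n^{1.06}\le|t|\le n^{2.05}$, and consider $t/d$ for $d=qn+O(\sqrt n)$. If $|t|\le(qn)^2/10$, some first difference with step $O(\sqrt n)$ has size between $cn^{-0.44}$ and $1/4$. For larger $|t|$, some second difference does. So, whatever the other degree is, $\|t\ell_{uv}\|\ge cn^{-0.44}$ with probability at least $c$. The degrees are independent given the edges among the matched vertices. Chernoff's bound and a net then give $\sum\|t\ell_{uv}\|^2\ge cn^{0.02}$ for all these $t$. Thus $X$ is smooth at scale $n^{-1.07}$.

Next, condition on all edges outside a fixed regular graph of degree about $n^{0.3}$. Let $\ell'_{uv}$ be the sum of the reciprocals of the conditionally expected degrees of $u$ and $v$. Then $\ell_{uv}-\ell'_{uv}=O(n^{-1.85+o(1)})$. By the Efron--Stein inequality, $X$ is a constant plus the sum of $\ell'_{uv}$ over the pairs present, up to $n^{-1.2+o(1)}$. The numbers $\ell'_{uv}$ lie within $n^{-3/2+o(1)}$ of $2/qn$, and have empirical variance at least $cn^{-3}$. The first fact handles $n^{0.36}\le|t|\le qn/10$, and the two together handle $qn/10\le|t|\le n^{1.08}$. In both ranges $\sum\|t\ell'_{uv}\|^2\ge cn^{0.02}$. Thus $X$ is smooth at scale $n^{-0.37}$.

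Finally, the Efron--Stein inequality over all pairs shows that $X$ is a constant plus $2/qn$ times the number of edges, up to $n^{-1/2+o(1)}$. The local limit theorem for the binomial distribution completes the proof, with the mean supplied by Janson's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The bounds on $f_1$ in Proposition~\ref{approx} depend only on $\ell$. In terms of these bounds we choose moderate numbers $y$, $Q_1$, $Q$, in this order, each sufficiently large. We then take $W$ and $\A$ from Proposition~\ref{local}, and $f$ and $f_1$ from Proposition~\ref{approx}. We may assume that $f_1$ is real.

Put $\Theta(\Gamma)=\sum_{j\le y,\ j^2\mid D}\ \sum_{d\mid j,\ d\le z}\mu(j/d)$, where $\mu$ is the M\"obius function. On the range $|\log D-a_n|\le\log n$, it equals $\mathbf 1_\T$ unless a square exceeding $y^2$ divides $D$. By Lemma~\ref{mass}, $\|\Theta-\mathbf 1_\T\|^2\le n^3y^{-1/4}$ on this range. The function $F=f_1^2\Theta^2$ is a nonnegative local polynomial that equals $f_1^2$ on $\T$.

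Let $(\omega_I)$ be the partition of unity by triangular functions of $\log D$ with mesh $1/Q_1$. Put
\[
\varrho_I=\E[\mathbf 1_\A\,\omega_I(\Gamma_W)]\Big/\sum_\Gamma w\,\omega_I .
\]
By Lemmas~\ref{mass} and~\ref{balanced} and Proposition~\ref{order}, the measure $w\sum_I\varrho_I\omega_I$ is within $o(1)$ of $\kappa\varphi_n(\log D)w$. Discarding mass $o(1)$, we keep only those $I$ that are supported in the range above and have $1/n\le\varrho_I\le n$.

Since $F\ge0$,
\[
\sum_{\T}w\,\omega_Iff_1^2\le\E[\mathbf 1_\A\,\omega_IF(\Gamma_W)].
\]
Evaluate the right side by Proposition~\ref{local}, after approximating $\omega_I$ by a Fourier integral. Evaluate $\varrho_I\sum w\,\omega_IF$ by Lemma~\ref{mass}. The main terms agree, because each factor $D^{i\upsilon}$ in $F$ is nearly constant on the support of $\omega_I$. By our choice of $y$, $Q_1$ and $Q$, it follows that
\[
\sum_I\varrho_I^{-2}\sum_\T w\,\omega_I(f-\varrho_I)f_1^2\le o(1).
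\]
Replacing $f_1$ by $f$ costs at most $\exp(5M^{1.9}-cM^2)=o(1)$. So, with $u_I=f/\varrho_I$,
\[
\sum_I\sum_\T w\,\omega_I\varrho_I\,u_I^2(u_I-1)\le o(1),\qquad\sum_I\sum_\T w\,\omega_I\varrho_I\,(u_I-1)=o(1).
\]
The second relation holds because both measures have mass $1-o(1)$. Subtracting gives $\sum_I\sum_\T w\,\omega_I\varrho_I(u_I-1)^2(u_I+1)=o(1)$. Hence $fw$ is within $o(1)$ of $w\sum_I\varrho_I\omega_I$ in total variation. It is also within $o(1)$ of the law of $\Gamma_W$, and Lemma~\ref{balanced} completes the proof.
\end{proof}

\section{Computing Averages}

\begin{proof}[Proof of Corollary~\ref{conj}]
By Theorem~\ref{main}, $\E F(\Jac(G(n,q)))=\kappa\sum w(\Gamma)F(\Gamma)\varphi_n(\log D)+o(1)$. Partial summation shows that this tends to $\overline F$. By \eqref{conv} the constant function $1$ has mean value $1$, so partial summation also gives the second equality.
\end{proof}

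\begin{proof}[Proof of Corollary~\ref{trees}]
Summing Theorem~\ref{main} over groups of a given order gives the law of $N$. On a fixed abelian group, the number of pairings in an isomorphism class is inversely proportional to $\#\Aut\Gamma$. This proves (1).

Suppose that a bounded function $F(N)$ has the same natural mean on the multiples of every fixed integer. By \eqref{conv}, this mean is also its mean value in our sense, so Corollary~\ref{conj} applies. Parts (2) and (3) now follow from Dickman's theorem, the Erd\H{o}s--Kac theorem, and the prime number theorem for the Liouville function \cite{Tenenbaum}. For the normalization in (3), note that $\log\log N=\log n+O(\log\log n)$ with probability $1-o(1)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bukh} B.~Bukh, \emph{Sums of dilates}, Combin. Probab. Comput. \textbf{17} (2008), 627--639.

\bibitem{CKLPW} J.~Clancy, N.~Kaplan, T.~Leake, S.~Payne, and M.~M. Wood, \emph{On a Cohen--Lenstra heuristic for Jacobians of random graphs}, J. Algebraic Combin. \textbf{42} (2015), 701--723.

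\bibitem{CLP} J.~Clancy, T.~Leake, and S.~Payne, \emph{A note on Jacobians, Tutte polynomials, and two-variable zeta functions of graphs}, Experiment. Math. \textbf{24} (2015), 1--7.

\bibitem{CS} J.~H. Conway and N.~J.~A. Sloane, \emph{Sphere packings, lattices and groups}, third ed., Springer, 1999.

\bibitem{Gowers} W.~T. Gowers, \emph{Decompositions, approximate structure, transference, and the Hahn--Banach theorem}, Bull. Lond. Math. Soc. \textbf{42} (2010), 573--606.

\bibitem{HB} D.~R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. \textbf{72} (1995), 235--275.

\bibitem{Hodges} E.~Hodges, \emph{The distribution of sandpile groups of random graphs with their pairings}, arXiv:2311.07078.

\bibitem{Janson} S.~Janson, \emph{The numbers of spanning trees, Hamilton cycles and perfect matchings in a random graph}, Combin. Probab. Comput. \textbf{3} (1994), 97--126.

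\bibitem{NW} H.~H. Nguyen and M.~M. Wood, \emph{Local and global universality of random matrix cokernels}, arXiv:2210.08526.

\bibitem{Odlyzko} A.~M. Odlyzko, \emph{On subspaces spanned by random selections of $\pm1$ vectors}, J. Combin. Theory Ser. A \textbf{47} (1988), 124--133.

\bibitem{RT} P.~Raghavendra and N.~Tan, \emph{Approximating CSPs with global cardinality constraints using SDP hierarchies}, Proc. SODA 2012, 373--387.

\bibitem{Shen} J.~Shen, \emph{Quantative universality for cokernels of matrices with symmetries}, arXiv:2601.09704.

\bibitem{Tao} T.~Tao, \emph{Sumset and inverse sumset theory for Shannon entropy}, Combin. Probab. Comput. \textbf{19} (2010), 603--639.

\bibitem{Tenenbaum} G.~Tenenbaum, \emph{Introduction to analytic and probabilistic number theory}, third ed., Amer. Math. Soc., 2015.

\bibitem{Wall} C.~T.~C. Wall, \emph{Quadratic forms on finite groups, and related topics}, Topology \textbf{2} (1964), 281--298.

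\bibitem{Wood} M.~M. Wood, \emph{The distribution of sandpile groups of random graphs}, J. Amer. Math. Soc. \textbf{30} (2017), 915--958.

\end{thebibliography}
\end{document}
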